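# The Calabi–Yau conjectures for embedded surfaces of finite genus

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

We prove here that a complete embedded minimal surface of finite genus in $\mathbf R^3$ is proper, with no assumption on its ends. Most of the work goes into a scale-invariant estimate for intrinsic balls in embedded minimal planar domains.

Calabi conjectured in 1965 that a complete minimal surface cannot be bounded, and that a non-flat one cannot lie in a slab [Ca]. Jorge–Xavier [JX] and Nadirashvili [Na] found immersed counterexamples. For embedded surfaces, Colding and Minicozzi [CM2] proved a chord arc bound for disks and deduced that a complete surface of finite topology is proper. Meeks, Pérez and Ros conjectured that finite genus is enough ([MPR3], Conjecture 1.1). Our main result confirms this.

**Theorem 0.1.** *Every connected, complete, embedded minimal surface in $\mathbf R^3$ with finite genus and compact, possibly empty, boundary is proper.*

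The halfspace theorem [HM] and the classification of properly embedded planar domains, completed in [MPR1], now give the following for connected surfaces without boundary.

**Corollary 0.2.** *A complete embedded minimal surface of finite genus that lies in a halfspace is a plane.*

**Corollary 0.3.** *A complete embedded minimal surface of genus zero is a plane, a helicoid, a catenoid or a Riemann example.*

Theorem 0.1 rests on a local result, Proposition 1.2, which extends the weak chord arc bound of [CM2] from disks to planar domains. One consequence is an effective form of Calabi's first conjecture.

**Theorem 0.4.** *There is a constant $C$ with the following property. Let $\Sigma\subset\mathbf R^3$ be an embedded minimal surface, and let $\mathcal B_R(x)$ be an intrinsic ball of genus at most $g$ with compact closure in $\Sigma\setminus\partial\Sigma$. Set $r=R/(C(g+1))$. Then $\mathcal B_R(x)$ contains an intrinsic ball of radius $r$ on which $|A|\le 1/(100r)$. In particular,*
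$$R\le 2C\,(g+1)\sup_{y\in\mathcal B_R(x)}|y-x| .$$

The proof of Theorem 0.1 has four steps.

1. We study compact planar domains whose boundary is either far away or near finitely many points. Stable surfaces can be placed between such domains, and they force flat regions to spread out along planes.
2. We show that every intrinsic ball contains a flat ball of comparable size. Otherwise the surface branches exponentially, and two branches come exponentially close.
3. We show that two flat regions that are extrinsically close but intrinsically far apart extend to large graphs with small holes. Distant parts of the surface cannot pass through these holes, so two such graphs confine the surface. Steps 2 and 3 are proved together by induction on the scale.
4. A non-proper surface would have two disjoint ends accumulating on the same plane. A stable surface between them gives a contradiction.

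After [CM2], Meeks and Rosenberg proved properness when the injectivity radius is positive [MR]. The best previous result for finite genus is the following, which we use in Step 4.

**Theorem 0.5** ([MPR3], Theorems 1.3 and 3.3). *A connected, complete, embedded minimal surface of finite genus with compact, possibly empty, boundary is proper if and only if it has countably many ends.*

Thus the open case was that of uncountably many ends; see the survey [Pe], and [AMT] for recent work in $\mathbf R^4$. We do not settle infinite genus. There properness is expected to fail; see [FMM] and the introduction of [MPR3].

Several ideas are taken from earlier work. The induction on the scale, and the continuation of two nearby sheets by the Harnack inequality, come from [CM2]. Stable surfaces between necks, and the principle that a sheet meets at most two necks, come from [CM3], which treats surfaces already known to be compact in a ball. The barrier construction goes back to [MY], and limit planes are used as in [MR]. The appendix builds on the stability lemma of [CM3] and [MPR2].

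Extrinsic and intrinsic balls are written $B_r(x)$ and $\mathcal B_r(x)$, and $D_r$ is a planar disk. Until Section 6, $\Sigma$ is a compact, connected, embedded minimal surface of genus zero. We write $d$ for intrinsic distance and $d_\partial(x)=d(x,\partial\Sigma)$.

A simple closed curve in the interior of $\Sigma$ has two *sides*, the components of its complement. It is *essential* if neither side is a disk, and then both sides contain part of $\partial\Sigma$. Let $I(x)\le d_\partial(x)$ be the injectivity radius. If $I(x)<d_\partial(x)$, there is a simple geodesic loop at $x$ of length $2I(x)$, and it is essential by Gauss–Bonnet.

## 1. Theorem 0.4 and estimates for intrinsic balls

### 1.1. The main proposition

Define the flatness radius
$$\rho(x)=\sup\{r\le d_\partial(x):\ |A|\le 1/(100r)\text{ on }\mathcal B_r(x)\}.$$
This function is $1$-Lipschitz. The *flat disk* $\mathcal B_{\rho(x)}(x)$ is a graph with gradient at most $1/50$. Hence $\rho\le\ell$ along any essential curve of length $\ell$.

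**Definition 1.1.** Fix $K\ge1$ and $0<\theta<1$. We say that $\Sigma$ is *controlled at $(x,r)$* if $d_\partial(x)>r$ and the following hold.

* **(H1)** $\mathcal B_r(x)$ contains a point where $\rho\ge r/K$.
* **(H2)** If $\rho(x)\ge\theta r$, there are points $t_1,t_2\in\mathbf R^3$ and $x'\in\mathcal B_{\theta r}(x)$, with $|x'-t_j|\ge\theta r/10$, such that the component of $x'$ in
$$\Sigma\cap B_r(x)\setminus\big(\overline B_{\theta^{10}r}(t_1)\cup\overline B_{\theta^{10}r}(t_2)\big)$$
has closure disjoint from $\partial\Sigma$.

It is *controlled up to scale $R$ near a set $X$* if it is controlled at $(x,r)$ whenever $r\le R$ and $d(x,X)\le R$.

The two small balls allow us to cut off a long stack of sheets, joined in succession by tiny necks, above and below $x$.

**Proposition 1.2.** *There are constants $K,\theta,\Lambda$ such that every $\Sigma$ is controlled at $(x,r)$ whenever $d_\partial(x)\ge\Lambda r$.*

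*Proof of Theorem 0.4, assuming Proposition 1.2.* Along a shortest path from $x$ to $\partial\mathcal B_R(x)$, place $g+1$ disjoint balls of radius $R/(4g+4)$ inside $\mathcal B_R(x)$. One of them has genus zero. Apply (H1) to a compact subdomain of it that contains the concentric ball of half the radius. This gives the flat ball, whose Euclidean diameter is at least its radius. ∎

### 1.2. Results for disks

We need three consequences of the theory of embedded minimal disks.

**Lemma 1.3** ([CM1], [CM2]). *There is $c_0>0$ such that the following hold when $I(x)\ge r$.*

*(a) $\mathcal B_r(x)$ contains a point where $\rho\ge c_0r$.*

*(b) If $I(x')\ge r$, $d(x,x')\ge2r$ and $|x-x'|\le c_0r$, then $\rho(x),\rho(x')\ge c_0r$.*

*(c) If $\mathcal B_r(x)\subset\{x_3>0\}$ and $x_3(x)<c_0r$, then $\rho(x)\ge c_0r$.*

Indeed, by Proposition 1.1 of [CM2], the component of $x$ in an extrinsic ball of radius comparable to $r$ is a compact disk inside $\mathcal B_r(x)$. Then (b) is the one-sided curvature estimate for two disjoint disks ([CM1], Corollary 0.4), and (c) is its intrinsic form ([CM2], Corollary 0.8). For (a), either the curvature is bounded near $x$, or this disk contains a multi-valued graph of small gradient extending to a radius comparable to $r$ ([CM1], Theorem 0.7).

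### 1.3. Sheets

Let $\varepsilon\le10^{-4}$. An *$(\varepsilon,r)$-sheet at $x$* is a subsurface $T\subset\Sigma$ containing $x$ that, in suitable coordinates centered at $x$, is the graph of a function $u$ over $\overline D_R\setminus\bigcup_jD_s(c_j)$, where:

* $r/\varepsilon\le R\le2r/\varepsilon$, $|u|\le\varepsilon r$ and $|\nabla u|\le\varepsilon$;
* $s\le\varepsilon r$, and the disks $D_{s/\varepsilon}(c_j)$ are disjoint and lie in $D_R$;
* $\rho\ge s/2$ on $T$.

The inner boundary curves are the *hole circles*. Filling each one with a graph in its convex hull gives a graph $\widehat T$, so we may speak of points above or below $T$. The *columns* of $T$ are the vertical solid cylinders of radius $20s$ about its holes.

Two $(\varepsilon,r)$-sheets at points within $20r$ of each other are nearly parallel. Otherwise they would cross along a curve too long to be covered by holes. We may therefore use a common vertical direction. The columns of the two sheets are too sparse to disconnect the disk of radius $r/(2\varepsilon)$. Hence, over this disk and outside the columns, one sheet lies weakly below the other. This order is transitive.

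### 1.4. Limits

All limits are taken along a fixed free ultrafilter, and "for large $n$" refers to it. This avoids repeated passage to subsequences.

Suppose $x_n\in\Sigma_n$ is bounded in $\mathbf R^3$ and $\lim\rho(x_n)>0$. Consider the sequences $y_n$ with $d(x_n,y_n)$ bounded and $\lim\rho(y_n)>0$, identifying two of them when their distance tends to zero. The limits of flat disks make this set an immersed minimal surface. The component of $(x_n)$ is the *regular limit* at $x_n$. Each of its compact subdomains is a smooth limit of subdomains of $\Sigma_n$.

An *incomplete end* of a surface is a divergent path of finite length. It converges to a point $q\in\mathbf R^3$, and we say that it lies *over* $q$. The surface is *complete off $Y$* if all its incomplete ends lie over $Y$.

Call bounded sequences $x_n,x_n'$ *twins* if $\lim\rho>0$ and $d_\partial\to\infty$ at both, while
$$|x_n-x_n'|\to0,\qquad d(x_n,x_n')\to\infty .$$
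Their flat disks are disjoint, so by the maximum principle they have the same limit near the common center. Applying the construction above to pairs $(y_n,y_n')$ with $|y_n-y_n'|\to0$ gives a connected minimal surface $L$, the *twin limit*. Each compact subdomain of $L$ has two disjoint lifts to $\Sigma_n$.

**Lemma 1.4.** *A twin limit is two-sided and stable. If it has an incomplete end over $q$, then one of the two lifts of that end leads to points $y_n\to q$ with $I(y_n)\to0$.*

*Proof.* One lift is the normal graph of a positive function over the other. By the Harnack inequality these functions, normalized at the base point, converge to a positive Jacobi field.

Along an incomplete end, the smaller of the two limiting values of $\rho$ tends to zero. A diagonal argument gives pairs $y_n,y_n'\to q$ on the lifts with $\min(\rho(y_n),\rho(y_n'))\to0$. Now apply Lemma 1.3(b). ∎

**Lemma 1.5.** *There is $C$ with the following property. Suppose $s=\min(\rho(y),\rho(y'))$ and $|y-y'|\le s/C$, and that $d(y,y')$, $d_\partial(y)$, $d_\partial(y')$ are at least $Cs$. Then the pair can be moved along paths of length at most $Cs$ until $\min\rho$ first equals $s/2$, with the two points staying within $C|y-y'|$ of each other.*

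*Proof.* Otherwise rescale so that $s=1$ and take a twin limit of counterexamples. If it were complete, it would be a plane [FS], and $\rho$ would tend to infinity at both points. So it has an incomplete end. Follow this end until $\min\rho=1/2$, and use the Harnack inequality to compare the separations. ∎

## 2. Compact planar domains with boundary near finitely many points

Let $Y\subset\mathbf R^3$ be finite. A sequence of compact subsurfaces $S_n\subset\Sigma_n\setminus\partial\Sigma_n$ is *proper off $Y$* if each compact subset of $\mathbf R^3\setminus Y$ misses $\partial S_n$ for large $n$.

### 2.1. Stable surfaces between two domains

Let $S,S'$ be disjoint compact embedded minimal surfaces, and choose $\tau$ so small that their $\tau$-tubular neighborhoods are regular and disjoint. A *separating set* $E$ is a set of least perimeter that contains the first tube and misses the second.

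Away from $\partial S\cup\partial S'$, the mean curvature vector of each tube boundary points weakly out of the tube, so these boundaries are barriers. By the maximum principle and regularity theory, $\partial E$ is a smooth, embedded, two-sided, stable minimal surface outside the $2\tau$-neighborhood of $\partial S\cup\partial S'$. In sequences we always take $\tau\to0$.

**Lemma 2.1.** *Let $S_n,S_n'$ be disjoint and proper off $Y$, with separating sets $E_n$. Suppose $a_n\in S_n$ and $z_n\in S_n'$ converge to points outside $Y$. Then there are a plane $P$ and single-valued graphs $G_n\subset\partial E_n$, converging smoothly to $P$ on compact subsets of $P\setminus Y$, with $a_n$ and $z_n$ on opposite sides.*

*Proof.* Let $p_n\in\partial E_n$ converge to a point outside $Y$. By the curvature estimate for stable surfaces [Sc], the regular limit $L$ of $\partial E_n$ at $p_n$ is complete off $Y$. It is also stable.

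Consider an incomplete end over $q$ and its level curve $|x-q|=r$, for small $r$, as in Lemma A.2. This curve is a limit of arcs of closed embedded curves $c_n\subset\partial E_n\cap\partial B_r(q)$. By Lemma A.1, every arc of $c_n$ of length $3\pi r$ is $C^1$-close to a great circle. These arcs cannot cross, so all the great circles are close to a single one. Being closed and embedded, $c_n$ winds around it once. Hence the level curve in $L$ is a circle, and by Lemma A.2(b), $L$ is a plane minus points of $Y$.

So every such $p_n$ lies on graphs of the stated kind. Join $a_n$ to $z_n$ by a path in a fixed compact subset of $\mathbf R^3\setminus Y$. It crosses $\partial E_n$ an odd number of times, and therefore crosses one of these graphs an odd number of times. ∎

**Corollary 2.2.** *Let $S_n,S_n'$ and $a_n$ be as above. Suppose $S_n'$ is connected with diameter bounded below, and let $z$ be any limit of points of $S_n'$. There is a closed halfspace $\Pi$, with $z\notin\operatorname{int}\Pi$, such that:*

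$(*)$ *for each compact $C\subset\mathbf R^3\setminus Y$, the component of $a_n$ in $S_n\cap C$ lies within $o(1)$ of $\Pi$.*

*Proof.* If $z\notin Y$, take the side of $P$ corresponding to $a_n$. In general, approximate $z$ by limit points of $S_n'$ outside $Y$, and take a limit of the resulting halfspaces. ∎

### 2.2. A flat region has at most two exits

Let $S_n$ be connected and proper off $Y$, and let $a_n\in S_n$ converge to a point outside $Y$, with $\lim\rho(a_n)>0$. Call $q\notin Y$ an *exit* if $a_n$ can be joined in $S_n$ to points $y_n\to q$ with $I(y_n)\to0$, by paths such that:

* they stay in a fixed compact subset of $\mathbf R^3\setminus Y$;
* outside each neighborhood of $q$, $\rho$ is bounded below on them independently of $n$.

The lengths of these paths need not be bounded.

**Lemma 2.3.** *There are at most two exits.*

*Proof.* Suppose $q_1,q_2,q_3$ are exits, and suppress the index $n$. Let $\gamma_i\to q_i$ be the corresponding geodesic loops, and let $F_i$ be the side of $\gamma_i$ in $S$ that does not contain $a$. The path to $q_j$ is uniformly flat near $q_i$, so it misses $\gamma_i$. Hence the $F_i$ are disjoint.

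Each $F_i$ reaches $\partial S$. So, inside a small ball about $q_i$, we can join $\gamma_i$ within $F_i$ to a point $b_i$ whose limit is outside $Y\cup\{q_1,q_2,q_3\}$.

Let $\{i,j,l\}=\{1,2,3\}$. Concatenate the paths to $b_j$ and $b_l$, and reroute the result inside flat disks near $q_i$. This joins $b_j$ to $b_l$ in $S\setminus F_i$, within a fixed compact subset of $\mathbf R^3\setminus(Y\cup\{q_i\})$.

Delete a thin collar of $\gamma_i$. Let $E_i$ be a separating set for the two remaining parts, containing the part in $F_i$, with the same $\tau$ for each $i$. Since
$$\operatorname{Per}(E_i\setminus E_j)+\operatorname{Per}(E_j\setminus E_i)\le\operatorname{Per}(E_i)+\operatorname{Per}(E_j),$$
both differences are again minimizers. We may thus assume that the $E_i$ are disjoint.

Lemma 2.1 gives a graph $G_i\subset\partial E_i$ with $b_i$ on one side and $b_j$, hence also $b_l$, on the other. The $G_i$ cannot cross, so their limit planes are parallel and they are ordered by height. For two indices, say $1$ and $2$, the point $b_i$ lies on the same side of $G_i$, say above. We may assume that $G_1$ is weakly below $G_2$. Then $b_1$ and $b_2$ are both above $G_1$, a contradiction. ∎

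### 2.3. Spreading along a plane

**Lemma 2.4.** *In the setting of Section 2.2, suppose that $(*)$ holds and that $\lim a_n$ lies in $P=\partial\Pi$. Let $Y'$ be the union of $Y$ and the exits. Then the flat disk about $a_n$ extends to single-valued graphs in $S_n$ that converge smoothly to $P$ on compact subsets of $P\setminus Y'$.*

*Proof.* Take $\Pi=\{x_3\ge0\}$. By the maximum principle, the flat disks about $a_n$ converge into $P$. After moving $a_n$ slightly, we may assume that its limit $a$ is not in $Y'$.

Call $b_n\to b\in P\setminus Y'$ *accessible* if $b_n$ is joined to $a_n$ by paths in a fixed compact subset of $\mathbf R^3\setminus Y'$ on which $\rho$ is bounded below.

We claim that every path $\sigma$ in $P\setminus Y'$ starting at $b$ lifts, from $b_n$, to paths along which $S_n$ converges smoothly to $P$. As long as $\rho$ is bounded below, the convergence to $P$ follows from $(*)$ and the maximum principle. At a first time $t$ of failure, a diagonal argument gives lifted points $y_n\to\sigma(t)$ with $\rho(y_n)\to0$. By $(*)$ and Lemma 1.3(c), $I(y_n)\to0$. Then $\sigma(t)$ is an exit, which is impossible. This proves the claim. It also gives $\lim\rho(b_n)\ge\frac12\operatorname{dist}(b,Y')$.

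It remains to show that a loop $\sigma$ at $a$ lifts to a closed curve. Suppose not. Distinct lifts are disjoint and keep their vertical order. So, after reversing $\sigma$ if necessary, its lift from $a_n$ ends directly below $a_n$, and repeated turns go strictly down.

Put $\delta=\frac14\operatorname{dist}(\sigma,Y')$. Lift as many turns as possible while keeping $\rho\ge\delta$, gradient at most $1/10$, and distance at most $\delta$ from $\sigma$. Since $S_n$ is compact, there are finitely many. The last endpoint $b_n$ lies below $a_n$ and, by $(*)$, above height $-o(1)$. Thus $b_n\to a$ is accessible, and the claim supplies one more turn. This is a contradiction. ∎

### 2.4. Domains supplied by (H1) and (H2)

Suppose $\rho\ge r$ along a path $\alpha$ of length at most $20r$, and (H2) holds at $(\alpha(0),R)$ with $\theta R\ll r\ll R$. Paths near $\alpha$ can be rerouted around the two small balls inside flat disks. So the component in (H2) contains every point of $\mathcal B_{r/2}(\alpha)$ at distance at least $\theta R$ from $t_1$ and $t_2$. After a slight smoothing we call it the *piece about $\alpha$*.

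The next lemma gives a large piece on a prescribed side of a short curve.

**Lemma 2.5.** *Let $\delta\le1/K$ be sufficiently small, let $\theta\le\delta^{100}$, and set $R=1/(10\delta)$. Suppose $\Sigma$ is controlled up to scale $R$ near $z$. Let $F$ be a side of an essential curve $\gamma$ of length at most $\delta^{100}$, with $z\in\overline F$; alternatively, let $\gamma=\emptyset$ and $F=\Sigma$.*

*Then the component of $z$ in $\Sigma\cap B_{2R}(z)$ contains a compact connected surface $S'\subset F\setminus\partial\Sigma$ that meets $B_{4\delta}(z)$ and leaves $B_{R/2}(z)$. Moreover, $\partial S'\cap B_{R/2}(z)$ lies in three balls of radius $\delta^{50}$.*

*Proof.* There is a point of $F$ within intrinsic distance $3\delta$ of $z$ and at distance at least $\delta$ from $\gamma$. By (H1), within $\delta/2$ of it there is a point with $\rho\ge\delta^2/2$. Fix $t_0\in\gamma$. In the flat disk about that point, choose $w$ with $\rho(w)\ge\delta^2/4$ and $|w-t_0|\ge\delta^2/10$.

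Apply (H2) at $(w,R)$ to obtain $w',t_1,t_2$. Remove $\gamma$ from the resulting component, and let $S'$ be the closure of the part containing $w'$.

Put $r_0=\delta^{100}$ and $r_1=r_2=\theta^{10}R$. Since $\log|x-t|$ is subharmonic on minimal surfaces, the function
$$u(x)=\sum_j\frac{\log(4R/|x-t_j|)}{\log(4R/r_j)}$$
is superharmonic. Here we sum only over those $t_j$ that lie in $B_{2R}(w)$, so each term is positive on $B_R(w)$. If $S'$ did not reach $\partial B_R(w)$, then $u\ge1$ on $\partial S'$. But for small $\delta$, each term is less than $1/4$ at $w'$. This contradicts the minimum principle. Finally, trim a thin collar along $\gamma$ and smooth the boundary. ∎

## 3. Extending (H1) to a larger scale

**Proposition 3.1.** *There is $K_0$ such that the following holds for $K\ge K_0$ and $\theta\le K^{-100}$. If $\Sigma$ is controlled at $(y,s)$ for all $y\in\mathcal B_{2r}(x)$ and $s\le r/5$, then (H1) holds at $(x,r)$.*

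We first show that a bound on the injectivity radius forces branching.

**Lemma 3.2.** *Let $F$ be a side of an essential curve $\gamma$ of length at most $\ell$. Suppose $I\le\ell/2<d_\partial$ within distance $40\ell$ of $\gamma$. Then $F$ contains two disjoint sides of essential curves that have length at most $\ell$ and lie within $31\ell$ of $\gamma$.*

*Proof.* Take $\ell=1$. For $w\in F$ with $2\le d(w,\gamma)\le30$, let $\gamma_w$ be the short geodesic loop at $w$, and let $F_w\subset F$ be its side not containing $\gamma$. Suppose no two of the $F_w$ are disjoint.

Choose $y\in F$ with $d(y,\gamma)=20$ and a shortest path $\sigma$ from $\gamma$ to $y$. Set $U=F\setminus F_y$. Suppose $w\in U$, $2\le d(w,\gamma)\le30$ and $d(w,y)\ge2$. Since $F_w$ meets $F_y$, it contains $\gamma_y$, so $\gamma_w$ meets $\sigma$.

It follows that every point of $U$ within $30$ of $\gamma$ is within $3$ of $\sigma$. By connectedness this holds for all of $U$. Thus $\partial U=\gamma\cup\gamma_y$.

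Let $m$ be the midpoint of $\sigma$. Integrating $\Delta|x-m|^2=4$ over $U$ gives $\operatorname{Area}(U)\le11$. The same identity on intrinsic balls gives $\operatorname{Area}(\mathcal B_s(m))\ge\pi s^2$. Since $\mathcal B_9(m)\subset U$, this is a contradiction. ∎

*Proof of Proposition 3.1.* Take counterexamples with $K=K_n\to\infty$, scaled so that $r=K$. Then $\rho<1$ on $\mathcal B_K(x)$. By Lemma 1.3(a), $I\le1/c_0$ on $\mathcal B_{K/2}(x)$.

*Step 1: twins that are exponentially close.* Iterating Lemma 3.2 gives $2^{cK}$ disjoint sides whose boundary curves lie in $\mathcal B_{K/6}(x)$, where $c>0$ is universal. In each side, take a point at distance $K/4$ from its boundary curve, and apply (H1) there at scale $K/10$. This gives $2^{cK}$ points of $\mathcal B_K(x)$ with $\rho\ge1/10$, at mutual intrinsic distance at least $K/4$.

Two of them, $x_n$ and $x_n'$, satisfy $|x_n-x_n'|\le e^{-c'K}$. Translate $x_n$ to the origin, and let $L$ be their twin limit.

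*Step 2: $L$ is complete off a finite set.* The pieces about $x_n$ and $x_n'$ at scale $K/10$ are proper off a finite set $Y$. Choose the base point of $L$ so that it is not over $Y$. An incomplete end over a point outside $Y$ can be reached by a path avoiding $Y$. By Lemma 1.4, it then lies over an exit of one of the two pieces. By Lemma 2.3, there are at most four such points.

*Step 3: a very short loop.* Apply Lemma 1.5 repeatedly. Each step halves $\min\rho$ and multiplies the separation by at most $C$. The initial separation is exponentially small, so we may take $O(\log K)$ steps. By Lemma 1.3(b), we reach an essential loop $\gamma_n$ of length at most $K^{-100}$.

The lengths of the steps are summable. They therefore define an incomplete end of $L$, which lies over $q=\lim\gamma_n$.

*Step 4: $L$ is planar.* Cut the piece about $x_n$ along $\gamma_n$, and let $S_n$ be the part containing the base point. Apply Lemma 2.5, with $\delta=1/K$, on the other side of $\gamma_n$ to obtain $S_n'$. These two sequences are disjoint and proper off a finite set.

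Corollary 2.2 gives a halfspace $\Pi\supset L$ with $q\notin\operatorname{int}\Pi$. Since $q\in\overline L$, we have $q\in\partial\Pi$. By Lemma A.2(a), $L\subset\partial\Pi$.

So $L$ is planar and complete off a finite set, and hence contains a flat disk of radius $2$. For large $n$, this contradicts $\rho<1$ on $\mathcal B_K(x)$. ∎

From now on, fix $K\ge K_0$ and put $\varepsilon_0=10^{-4}/K$.

## 4. Extending flat regions to sheets

### 4.1. The basic extension lemma

**Lemma 4.1.** *There are $\mu,\theta_0>0$ such that the following holds for $\theta\le\theta_0$. Let $\alpha$ be a path of length at most $20r$ on which $\rho\ge r$. Let $z\in\Sigma$ lie within $\mu r$ of the convex hull of $\alpha$, and suppose $\Sigma$ is controlled up to scale $r/\sqrt\theta$ near $\alpha\cup\{z\}$. Assume one of the following.*

*(i) An essential curve $\gamma$ of length at most $\mu r$ has $\alpha$ on one side and $z$ in the closure of the other.*

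*(ii) No path in $\Sigma\cap B_{r/\mu}(z)$ joins $z$ to $\alpha$.*

*Then $\alpha$ lies in an $(\varepsilon_0,r)$-sheet at $\alpha(0)$. In case (i) this sheet misses $\gamma$.*

*Proof.* Take counterexamples with $r=1$, $\alpha_n(0)=0$ and $\mu_n,\theta_n\to0$. Put $\delta_n=\max(\mu_n,\theta_n)^{1/100}$.

Let $S_n$ be the piece about $\alpha_n$ at scale $1/(10\delta_n)$, cut along $\gamma_n$ in case (i). Let $S_n'$ be given by Lemma 2.5 at $z_n$. By (i) or (ii), these are disjoint. They are proper off a finite set.

Corollary 2.2 gives a halfspace $\Pi$ that contains the limit of the tubes $\mathcal B_{1/2}(\alpha_n)$, with $\lim z_n\notin\operatorname{int}\Pi$. But $\lim z_n$ is in the convex hull of $\lim\alpha_n$. Hence $\lim\alpha_n$ touches $P=\partial\Pi$, and the limit of the tubes lies in $P$ by the maximum principle.

Lemma 2.4 extends the tubes to graphs converging to $P$ off a finite set. Points of this set that lie on $\lim\alpha_n$ are filled in by the tubes. Remove disks of a small fixed radius $s$ about the remaining points. For large $n$ the result is an $(\varepsilon_0,1)$-sheet containing $\alpha_n$. It misses $\gamma_n$, since $\rho\to0$ on $\gamma_n$. This is a contradiction. ∎

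Fix such a $\mu\le10^{-2}$, and fix $\theta\le\min(\theta_0,K^{-100},10^{-6})$.

### 4.2. Holes cannot be threaded

For an essential curve $\gamma$ of length $|\gamma|$, let $W(\gamma)$ be the component containing $\gamma$ of the set of points of $\Sigma$ within Euclidean distance $5|\gamma|/\mu^2$ of $\gamma$.

**Lemma 4.2.** *Let $\alpha$ be a hole circle of radius $s$ in a sheet, and let $y\in\alpha$. Let $\beta\subset\Sigma$ be a path with endpoints outside $B_{10s}(y)$. Suppose $\Sigma$ is controlled up to scale $s/\sqrt\theta$ near $\alpha\cup\beta$. Assume one of the following.*

*(a) $\beta$ misses the component of $\Sigma\cap B_{s/\mu}(y)$ containing $\alpha$.*

*(b) $\alpha$ lies in a side $F$ of an essential curve $\gamma$, and $\beta$ misses $F\cup W(\gamma)$.*

*Then $\beta$ has even intersection number with the disk filling $\alpha$.*

*Proof.* Close up $\beta$ by an arc outside $B_{10s}(y)$, and suppose the resulting loop links $\alpha$ modulo $2$. Then $\beta$ contains a point $z$ of the convex hull of $\alpha$.

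Apply Lemma 4.1 with $r=s/2$. If (b) holds and $|\gamma|\le\mu r$, we are in case (i). If (a) holds, we are in case (ii). Finally, if (b) holds and $|\gamma|>\mu r$, then (a) holds as well, because the component in (a) either lies in $F$ or meets $\gamma$ and lies in $W(\gamma)$.

So $\alpha$ lies in a new sheet $T'$. The component of $\alpha$ in $T'\cap B_{5s}(y)$ misses $\beta$. In this component, $\alpha$ is homologous modulo $2$ to the sum of the hole circles that it encloses. One of them, $\alpha'$, therefore links the loop. Its radius is at most $\varepsilon_0s$, and it satisfies whichever of (a), (b) was just used.

Repeat the argument. The radii decrease geometrically, so all steps take place inside $B_{10s}(y)$, and from some step on (a) holds. The circles converge intrinsically to a point of the component appearing in (a) at that step. Their convex hulls all meet $\beta$, so this point lies on $\beta$. This contradicts (a). ∎

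### 4.3. Counting necks

**Lemma 4.3.** *There is $N$ such that the following configuration cannot occur:*

* *$\gamma_1,\dots,\gamma_N\subset B_r(p)$ are essential curves of length at most $\mu r/(2K)$, with pairwise disjoint sides $F_i$;*
* *$\gamma_j\cap W(\gamma_i)=\emptyset$ for $i\ne j$;*
* *for distinct $i,j,l$, a path in $\Sigma\cap B_r(p)$ joins $\gamma_j$ to $\gamma_l$ and misses $F_i\cup W(\gamma_i)$;*
* *$\Sigma$ is controlled up to scale $r/\sqrt\theta$ near all these curves and paths.*

*Proof.* Put $r'=r/(2K)$. By (H1), there is $x_i\in F_i$, within distance $2r$ of $\gamma_i$, with $\rho(x_i)\ge r'$. If $N$ is large, three of these points lie within $\mu r'$ of each other.

Apply Lemma 4.1(i) to each of the three, taking $\alpha$ to be the point itself and $z$ to be another of the three. This gives three disjoint $(\varepsilon_0,r')$-sheets, one in each of the corresponding sides. Let $T_i$ be the middle one, and let $T_j,T_l$ be the others.

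Join $T_j$ to $T_l$ by a path $\beta\subset B_{10r}(p)$ that runs through $F_j$, along the given path, and through $F_l$. Choose its endpoints outside the columns of $T_i$. Then $\beta$ misses $F_i\cup W(\gamma_i)$. In particular it misses $T_i$, and by Lemma 4.2(b) it crosses each filled hole of $T_i$ an even number of times. Yet its endpoints are on opposite sides of $\widehat T_i$, a contradiction. ∎

### 4.4. Twins lie on large sheets

In the next proposition the sheet may be far larger than the scale at which control is assumed.

**Proposition 4.4.** *Given $\kappa,\varepsilon>0$, there are $\nu>0$ and $\lambda$ with the following property. Suppose $\Sigma$ is controlled up to scale $1$ near $\mathcal B_\lambda(x)\cup\mathcal B_\lambda(x')$, and*
$$\rho(x),\rho(x')\ge\kappa,\qquad|x-x'|\le\nu,\qquad d(x,x')\ge\lambda .$$
*Then there is an $(\varepsilon,1)$-sheet at $x$.*

*Proof.* Take counterexamples with $\nu\to0$ and $\lambda\to\infty$, and let $L$ be their twin limit. It suffices to show that $L$ is a plane minus a closed discrete set.

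Put $r_0=\sqrt\theta/10$, and let $L'$ be a component of $L\cap B_{r_0}(p)$, for any $p$. We claim that the incomplete ends of $L'$ lie over fewer than $2N$ points of $B_{r_0}(p)$.

If not, Lemma 1.4 gives essential loops $\gamma_1,\dots,\gamma_N$, all reached along the same lift, that shrink to distinct points $q_1,\dots,q_N$. Choose a base point of $L'$ not over these points. The path from it to the $j$-th end can be chosen to avoid $q_i$ for all $i\ne j$. Let $F_i$ be the side of $\gamma_i$ not containing the lifted base point. Since $W(\gamma_i)$ shrinks to $q_i$, the lifted paths give the configuration excluded by Lemma 4.3. This proves the claim.

Thus Lemma A.2 applies to each incomplete end, say over $q$. For small $r$, an arc of length $7r$ in its level curve $|x-q|=r$ is close to a great circle, and $q$ is within $o(r)$ of its convex hull. Fix such an $r$.

For large $n$, both lifts of the arc have $\rho\ge r/2$. By Lemma 1.4, $\Sigma_n$ contains an essential loop shrinking to $q$. Lemma 4.1(i), with $z$ on this loop, places each lift in a single-valued graph. Hence both lifts close up after one turn, and the level curve in $L$ is a circle. Lemma A.2(b) completes the proof. ∎

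## 5. The proof of Proposition 1.2

### 5.1. Extending (H2) to a larger scale

**Proposition 5.1.** *There is $\Lambda_0$ such that, if $\Sigma$ is controlled at $(y,s)$ for all $y\in\mathcal B_{\Lambda_0}(x)$ and $s\le1$, then (H2) holds at $(x,r)$ for $1\le r\le5$.*

*Proof.* Assume $\rho(x)\ge\theta r$. Put $\delta=\theta^{10}/100$, and choose $\varepsilon$ much smaller than $\delta/K$ and $\mu$. Let $\nu,\lambda$ be given by Proposition 4.4 with $\kappa=\delta/K$. We take $\Lambda_0$ large in terms of these constants.

*A finite family of sheets.* Choose a finite $\delta$-net, for the intrinsic distance, in
$$\{y\in\Sigma\cap B_6(x):\ 100/\varepsilon\le d(x,y)\le\Lambda_0/2\}.$$
By (H1), each net point has a point with $\rho\ge\kappa$ within distance $\delta$. Whenever there is an $(\varepsilon,1)$-sheet at that point, choose one and call it a *lid*. The lids are disjoint from $H=\mathcal B_{\theta r}(x)$.

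Consider a path in $B_5(x)$ from $H$ to a point at intrinsic distance $\Lambda_0/2$ from $x$. It passes near many of the chosen flat points, at mutual intrinsic distance at least $\lambda$. If $\Lambda_0$ is large, two of these are within $\nu$ in $\mathbf R^3$. By Proposition 4.4:

$(\dagger)$ every such path comes within intrinsic distance $2\delta$ of the center of a lid.

*The two nearest lids.* The lids are ordered as in Section 1.3. Their holes are tiny compared with $H$ and widely spaced. So, away from its columns, each lid is either above or below $\mathcal B_{\theta r/2}(x)$. Let $T^+$ be a lowest lid above it and $T^-$ a highest lid below it. If either does not exist, omit it from what follows.

Since $\Sigma$ has genus zero, exactly one boundary circle of $T^\pm$ separates $H$ from $T^\pm$. Call it the *base circle*. If it is a hole circle, let $t^\pm$ be a point on it. If it is the outer circle, or $T^\pm$ is omitted, take $t^\pm$ far from $x$. Choose $x'\in\mathcal B_{\theta r/2}(x)$ outside the columns of $T^\pm$, with $|x'-t^\pm|\ge\theta r/10$.

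*The lids confine $x'$.* Suppose a path in $B_r(x)$ starts at $x'$, avoids the balls of radius $\theta^{10}r$ about $t^\pm$, and reaches intrinsic distance $\Lambda_0/2$ from $x$. Use $(\dagger)$ to divert it to the center of a lid $T$. Then continue inside the flat disk there to a point $e\in T$ outside the columns of $T$ and $T^\pm$. The resulting path $\beta$ lies in $B_7(x)$ and stays at distance at least $\theta^{10}/2$ from $t^\pm$.

In particular, $\beta$ misses the base circle of $T^+$, and hence misses $T^+$. If the base circle is a hole circle, $\beta$ also misses the disk filling it.

Any other hole circle $\alpha$, of radius $s$, is separated from $\beta$ in $\Sigma$ by the base circle. The base circle is at distance at least $s/(2\varepsilon)>s/\mu$ from $\alpha$. So Lemma 4.2(a) applies to $\alpha$, and $\beta$ crosses $\widehat T^+$ an even number of times.

Thus $e$ is strictly below $T^+$, and likewise strictly above $T^-$. So $T$ lies strictly between $T^-$ and $T^+$, contrary to their choice. The component in (H2) therefore lies in $\mathcal B_{\Lambda_0/2}(x)$, and its closure misses $\partial\Sigma$. ∎

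### 5.2. Locating the first scale that is not controlled

*Proof of Proposition 1.2.* For an interior point $x$, let $r(x)$ be the supremum of those $R$ such that $\Sigma$ is controlled at $(x,r)$ for all $r\le R$. Clearly $r(x)\ge\rho(x)/10$. Since $\Sigma$ is compact and smooth,
$$a=\sup_x\frac{d_\partial(x)}{r(x)}<\infty .$$
Choose $x$ where the quotient exceeds $a/2$, and rescale so that $r(x)=4$. Then $d_\partial(x)>2a$. For $y\in\mathcal B_a(x)$ we have $d_\partial(y)>a$, and hence $r(y)>1$.

If $a\ge\max(\Lambda_0,10)$, Propositions 3.1 and 5.1 show that $\Sigma$ is controlled at $(x,r)$ for all $r\le5$. This contradicts $r(x)=4$. So $a<\max(\Lambda_0,10)$, which gives the proposition. ∎

## 6. Finite genus: The proof of Theorem 0.1

Suppose $M$ satisfies the hypotheses of Theorem 0.1 and is not proper. By Theorem 0.5, it has uncountably many ends. Removing a compact subdomain that contains the genus and the boundary, we obtain a connected genus zero subsurface $M_0$ with compact boundary and uncountably many ends.

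The space of ends of $M_0$ is compact, metrizable and totally disconnected. So the interior of $M_0$ contains four disjoint, closed, connected subsurfaces $M_1,\dots,M_4$, each with compact boundary and uncountably many ends. By Theorem 0.5 again, none of them is proper.

We apply the previous sections to large compact subdomains of $M_0$. By Proposition 1.2, control holds at $(y,r)$ whenever $d(y,\partial M_0)\ge\Lambda r$.

### 6.1. Limit planes

A *limit plane* of $M_i$ is a limit of $(\varepsilon_j,1)$-sheets in $M_i$ that leave every compact subset of $M$, where $\varepsilon_j\to0$.

Suppose $y_j\in M_i$ diverges in $M$ and converges to $p\in\mathbf R^3$. Given $\delta>0$, (H1) gives $y_j'\in\mathcal B_\delta(y_j)$ with $\rho(y_j')\ge\delta/K$. Pass to a convergent subsequence, and apply Proposition 4.4 to pairs of its terms. We obtain $(\varepsilon_j,1)$-sheets at $y_j'$, where $\varepsilon_j\to0$ so slowly that the sheets diverge in $M$. Thus $M_i$ has a limit plane within $\delta$ of $p$.

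The surface $M_0$ cannot cross a limit plane, since a fixed disk crossing it transversally would meet the approximating sheets. By the maximum principle, the interior of $M_0$ lies strictly on one side of each limit plane. As $M_0$ accumulates on all of each limit plane, these planes are parallel and there are at most two of them. Letting $\delta\to0$ shows that $p$ lies on a limit plane of $M_i$.

Each $M_i$ has a nonempty set of limit planes, and there are at most three such sets. So we may assume that $M_1$ and $M_2$ have the same limit planes.

### 6.2. Compactness in extrinsic balls

For large $R$, let $M_i^R$ be the union of the components of $M_i\cap\overline B_R$ that meet $\partial M_i$.

**Lemma 6.1.** *$M_1^R$ and $M_2^R$ are compact.*

*Proof.* Suppose $M_1^R$ contains a divergent sequence $y_j$. A subsequence converges to a point of a limit plane $P$. Choose coordinates so that $P=\{x_3=0\}$ and $x_3>0$ in the interior of $M_0$. On $\partial M_1\cup\partial M_2$ we then have $x_3\ge h$ for some $h>0$.

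Since $P$ is also a limit plane of $M_2$, choose an $(\varepsilon,1)$-sheet $T\subset M_2$ very close to $P$, with $\varepsilon$ very small. The filled graph $\widehat T$ has positive minimum height.

Take $\delta$ small in Section 6.1. The sheets at the points $y_j'$ then converge to $P$. So for large $j$ there is a path $\beta\subset M_1$, within distance $1$ of $B_R$, from $\partial M_1$ to a point below $\widehat T$ and outside its columns.

Every path in $M$ from a hole circle of $T$ to $\beta$ crosses $\partial M_2$, which is at height at least $h$. Hence Lemma 4.2(a) applies to each hole, and $\beta$ crosses $\widehat T$ an even number of times. But $\beta$ starts above $\widehat T$ and ends below it, a contradiction. The same proof applies to $M_2^R$. ∎

### 6.3. A stable disk between the two ends

*Proof of Theorem 0.1.* Let $P=\{x_3=0\}$ be a common limit plane, with $M_0$ above it. Choose sheets $T_j\subset M_1$ and $T_j'\subset M_2$ converging to $P$. We can arrange that some vertical line within distance $1$ of the origin meets them at points $a_j$ and $a_j'$, with $a_j$ below $a_j'$.

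Fix $b\in\partial M_1$, and join it to $a_j$ by a path $\beta_j\subset M_1$. Let $C$ be the constant of Lemma A.1 for $\varepsilon=1/10$. Choose $R_j\to\infty$ so that $\partial B_{R_j}$ is transverse to $M$ and
$$T_j\cup\beta_j\subset M_1^{R_j},\qquad T_j'\subset M_2^{R_j},\qquad\beta_j\subset B_{R_j/(2C)} .$$
By Lemma 6.1, there is a separating set for $M_1^{R_j}$ and $M_2^{R_j}$. Its boundary $G_j$ meets the vertical segment from $a_j$ to $a_j'$ at a point $g_j$.

The plane $P$ is at positive distance from $\partial M_1\cup\partial M_2$. So, near compact subsets of $P$, the stable surfaces $G_j$ have bounded curvature. Their regular limit at $g_j$ meets $P$. It cannot cross $P$, because $G_j$ misses $T_j$. It is therefore all of $P$.

By Lemma A.1, there is $R_0>|b|+2$, independent of $j$, such that
$$|A|\le\frac1{10|x|}\quad\text{on }G_j\cap\{R_0\le|x|\le R_j/(2C)\}.$$
For large $j$, the component of $g_j$ in $G_j\cap\overline B_{R_0}$ is a graphical disk close to $P$, with $a_j$ below it and $b$ above it.

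The displayed bound shows that all critical points of $|x|^2$ on $G_j$ in this range of radii are nondegenerate minima. So components of sublevel sets never merge there. Our disk therefore extends to a properly embedded disk in $\overline B_{R_j/(2C)}$ that meets $\overline B_{R_0}$ in nothing else.

This larger disk separates $a_j$ from $b$ in $\overline B_{R_j/(2C)}$. Hence it meets $\beta_j\subset M_1^{R_j}$, which is impossible. ∎

## Appendix A. Stable surfaces near a point

We use the curvature estimate for two-sided stable minimal surfaces [Sc], and the theorem that complete ones are planes [FS]. We also use the *stability lemma*: a two-sided stable minimal surface that is complete off one point is flat ([MPR2], Lemma 3.3; found independently in [CM3]).

**Lemma A.1.** *Given $\varepsilon>0$, there is $C$ with the following property. Let $\Gamma$ be a two-sided stable minimal surface with no boundary or incomplete end in $\{a<|x|<b\}$. Let $x\in\Gamma\setminus\{0\}$ satisfy $Ca\le|x|\le b/C$. Then $|A|(x)\le\varepsilon/|x|$.*

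*If, in addition, the component of $x$ in $\Gamma\cap\overline B_{|x|}$ meets $B_{|x|/C}$, then the tangent plane at $x$ passes within $\varepsilon|x|$ of the origin.*

*Proof.* Rescale counterexamples with $C\to\infty$ so that $|x|=1$. Their regular limit at $x$ is stable and complete off the origin, hence flat. This gives the first assertion. If the limit lies in a plane missing the origin, it is that whole plane. The component in the second assertion then stays a definite distance from the origin. ∎

**Lemma A.2.** *Let $L$ be a connected, two-sided, stable minimal surface with an incomplete end over $q$. Suppose that, for some $r_0$, the component of $L\cap B_{r_0}(q)$ containing the tail of this end has no incomplete end over $B_{r_0}(q)\setminus\{q\}$.*

*Then, for small $r$, the component $Z$ of $L\cap B_r(q)$ containing the tail is a product $c\times(0,r)$. Here $c$ is a circle or a line, and the second coordinate is $|x-q|$. Every blow-up of $Z$ at $q$ covers a punctured plane through $q$. Moreover:*

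*(a) If $Z$ lies in a closed halfspace whose boundary contains $q$, then $L$ lies in that boundary.*

*(b) If every incomplete end of $L$ is of this kind, with $c$ a circle, then $L$ is a plane minus a closed discrete set.*

*Proof.* By Lemma A.1, $|x-q|\,|A|\to0$ as $x\to q$ in $Z$. So for small $r$, the function $|x-q|^2$ is strictly convex along geodesics in $Z$.

If this function had a critical point, it would increase along every geodesic from that point. These geodesics would sweep out $Z$ as a relatively compact disk, which is impossible. So there is no critical point.

A blow-up lying in a plane that misses $q$ would produce a critical point. Thus all blow-up planes pass through $q$, and $|\nabla|x-q||\to1$. The gradient flow gives the product structure.

For (a), let $u\ge0$ be the height above the boundary plane, and suppose $u>0$ on $Z$. Positive harmonic functions on a covering of the punctured plane are constant. By blowing up and using the Harnack inequality, we get $|x-q|\,|\nabla\log u|\to0$. Along a flow line to $q$, this gives $u\ge c'|x-q|^{1/2}$ for some $c'>0$, contradicting $u\le|x-q|$. So $u$ vanishes somewhere, and hence everywhere.

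For (b), the level circles have length $(2\pi+o(1))|x-q|$, so each such $Z$ is conformally a punctured disk. The bounded harmonic coordinate functions extend across the puncture. There is no branching, because the level circles wind once. Filling all the punctures gives a complete two-sided minimal surface, which is stable since points have zero capacity. It is therefore a plane. ∎
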